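# Solving Markov Decision Processes in $\tilde O(m^{3/2})$ Time for Probabilistic Model Checking

Claude

*Autonomous unpublished manuscript*

**Abstract.** Quantitative model checking of a Markov decision process (MDP) consists of a graph analysis followed by a linear program. For automata with generalized Rabin pairs, the graph analysis takes near-linear time per pair. For the linear program, the known bounds that are polylogarithmic in the horizon and the precision are at least quadratic, even on sparse models. We give a randomized algorithm that solves a discounted MDP of size $m$ with $n$ state–action pairs in time $\tilde O(m\sqrt n)$, where the discount and the precision enter only through logarithmic factors. Consequently, certified bounds on the maximal probability of a condition with $k$ generalized Rabin pairs can be computed in time $\tilde O(km+m^{3/2})$, after reading the condition.

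## 1 Introduction

*Probabilistic model checking.* To check an MDP against an LTL formula, one builds its product with a deterministic automaton, finds the accepting end components, and maximizes the probability of reaching them [BK08]. Chatterjee, Gaiser and Křetínský [CGK13] showed that this can be done directly for generalized Rabin pairs, which keeps the product small. For $k$ pairs, their algorithm computes $k$ decompositions into maximal end components (MECs) and solves one linear program. A MEC decomposition now takes near-linear expected time [CDHS19], so the linear program is the bottleneck.

*Solving MDPs.* There are three main approaches. The first is value iteration and its refinements [HM18, SWWY18], whose bounds are polynomial in the horizon. The second is policy iteration, which can take exponentially many rounds [Fea10]. The third is to use interior point methods, whose bounds are polylogarithmic in the horizon. For $|S|$ states, $n$ state–action pairs and size $m$, they take time $\tilde O((m+|S|^2)\sqrt{|S|})$ [LS15], $\tilde O(n|S|+|S|^{2.5})$ [BLL+21], or roughly $n^{\max(\omega,\,2+1/18)}$ [JSWZ21], where $\omega$ is the exponent of matrix multiplication.

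The models arising in verification are usually sparse, with $m=O(|S|)$, and then all these bounds are worse than quadratic. Even for a single general sparse linear system, a near-quadratic bound on bit operations is recent [Kel26].

*Related techniques.* Markov chains can be solved in near-linear time using directed Laplacian solvers [CKK+18]. Network flows can be solved in time $\tilde O(m^{3/2})$ because their Newton systems are Laplacian [DS08]. The Newton systems of an MDP are not, and our algorithm never solves them.

We borrow several ideas: stopping random walks at sampled terminals [DGGP19, AMV21], Douglas–Rachford splitting [LM79], width reduction [CKM+11], resetting integrators [Cle58], and sampled preconditioners [SS11, LS15]. Closest in spirit is the work of Karmarkar, O'Carroll and Sidford [KOS25], who combine proximal steps with a learned low-rank model to save matrix–vector products in zero-sum games.

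*Our results.* Our contributions are as follows.

1. We solve discounted MDPs in expected time $\tilde O(m\sqrt n)$, obtaining a deterministic $\varepsilon$-optimal strategy and a certificate (Theorem 10). To our knowledge, this is the first subquadratic bound for general sparse MDPs that is polylogarithmic in the horizon and in $1/\varepsilon$. For such MDPs it lowers the exponent from above $2$ to $3/2$.
2. We replace the linear-programming term in the bound of [CGK13] by $\tilde O(m^{3/2})$, for approximation with certified error (Theorem 11).
3. We obtain these bounds from two results of independent interest. The sensitivity matrix of an MDP is close to a low-rank matrix under every weighting of its rows and columns (Lemma 7). Systems of inequalities with such a matrix, of dimension $d$, can be solved approximately with $\tilde O(\sqrt d)$ matrix–vector products (Theorem 8).

## 2 Preliminaries

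In this section, we define the models and state the tools we use. Running times count operations on real numbers. The notation $\tilde O$ hides factors polylogarithmic in the input size, the horizon and $1/\varepsilon$. Inequalities between vectors are entrywise, and $\preceq$ is the semidefinite order.

### 2.1 MDPs and generalized Rabin pairs

**Definition 1 (MDP).** An *MDP* has a finite set $S$ of states and pairwise disjoint nonempty sets $\mathrm{Act}(s)$ of actions. Each action $a$ has a vector $p_a\ge 0$ of successor probabilities with sum at most $1$. The missing mass is the probability of stopping. We write $n$ for the number of actions. The *size* $m$ is $n$ plus the number of nonzero transition probabilities.

In the graph model of [CGK13], $m$ is the number of edges up to a constant factor. For model checking, every $p_a$ has sum $1$. A run satisfies the *generalized Rabin pair* $(F_i,\{I_i^1,\dots,I_i^{\ell_i}\})$ if it visits $F_i$ finitely often and every $I_i^j$ infinitely often. A *GRP condition* is a disjunction of such pairs.

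### 2.2 Discounted MDPs

**Definition 2 (Discounted MDP).** An MDP is *$\delta$-discounted* if every $p_a$ has sum at most $1-\delta$. Its horizon is $1/\delta$. Given rewards $r_a\in[0,1]$, let $\mathrm{val}^\sigma$ be the vector of expected total rewards under a strategy $\sigma$, and let $\mathrm{val}^*$ be the optimum.

Let $A$ be the $n\times|S|$ matrix whose row for $a\in\mathrm{Act}(s)$ is the unit vector of $s$ minus $p_a$. The *slack* of $v\in\mathbb R^S$ is $z=Av-r$. An *$\varepsilon$-certificate* is a vector $v$ together with a memoryless deterministic strategy $\sigma$ such that $z\ge0$ and $z_{\sigma(s)}\le\varepsilon\delta$ for all $s$. It can be checked in linear time, and it implies
$$v-\varepsilon\le \mathrm{val}^\sigma\le\mathrm{val}^*\le v .$$
Indeed, every memoryless deterministic strategy $\tau$, including an optimal one, satisfies $v-\mathrm{val}^\tau=(I-P_\tau)^{-1}z_\tau$. Here $P_\tau$ is its transition matrix, and $(I-P_\tau)^{-1}$ is nonnegative with row sums at most $1/\delta$.

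### 2.3 Tools

An *Eulerian Laplacian* is a square matrix with nonpositive off-diagonal entries whose row and column sums are zero.

**Fact 3 ([CKK+18]).** Let $\mathcal L$ be an Eulerian Laplacian with $m$ nonzero entries, let $U=(\mathcal L+\mathcal L^\top)/2$, and let $c$ lie in the image of $\mathcal L$. With high probability, one can compute $y$ with $\|y-\mathcal L^+c\|_U\le\alpha\|\mathcal L^+c\|_U$. The time is $m$ times a factor polylogarithmic in $m$, $1/\alpha$ and the condition number of $U$.

**Fact 4 (Central path [Wri97]).** Let $r\in\mathbb R^n$, $x>0$ and $Av-r>0$. For every $\mu>0$ there are $x^*>0$ and $v^*$ with $A^\top x^*=A^\top x$ and $x^*_a(Av^*-r)_a=\mu$ for all $a$.

**Fact 5 (Matrix Chernoff bound [Tro12]).** Let $X$ be the sum of a fixed positive semidefinite matrix and independent positive semidefinite matrices $X_i$, all of dimension at most $d$. If $X_i\preceq\alpha\,\mathbb EX$ always holds, then $\frac12\mathbb EX\preceq X\preceq2\,\mathbb EX$ with probability at least $1-2d\exp(-1/(8\alpha))$.

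## 3 Probabilistic Model Checking

In this section, we reduce model checking to systems of linear inequalities with a special structure. We first identify the structure, then solve discounted MDPs, and finally treat generalized Rabin pairs.

### 3.1 The sensitivity matrix

**Definition 6 (Compressible matrix).** A matrix $M$ is *$C$-compressible* if its entries have absolute value at most $C$ and the following holds. For every assignment $w$ of weights in $[0,1]$ to its rows and columns, there is a matrix $M'$ with
$$\operatorname{rank}(M-M')+\sum_{i,j}w_iw_j(M'_{ij})^2\le C(1+\|w\|_1).$$

Identity matrices and single rows with bounded entries are $O(1)$-compressible. The property is preserved by transposition, by negation and by padding with zeros. Up to the constant, it is also preserved by sums of boundedly many matrices.

A *flow* of a discounted MDP is a vector $x>0$ with $A^\top x>0$. Let $N_{sa}=1$ if $a\in\mathrm{Act}(s)$, and $N_{sa}=0$ otherwise. Define
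$$B=\operatorname{diag}(x)A,\qquad L=NB,\qquad \Gamma=BL^{-1}N .$$
The matrix $L$ is strictly diagonally dominant, hence invertible. We call $\Gamma$ the *sensitivity matrix*. Since $\Gamma B=B$, it is a projection onto the range of $B$.

**Lemma 7.** For every flow, $\Gamma$ is $5$-compressible.

*Proof.* Put $y_s=\sum_{a\in\mathrm{Act}(s)}x_a$ and $K_{st}=\sum_{a\in\mathrm{Act}(s)}x_ap_a(t)$, so that $L=\operatorname{diag}(y)-K$. The *forward chain* moves from $s$ to $t$ with probability $K_{st}/y_s$. The *backward chain* moves from $t$ to $s$ with probability $K_{st}/y_t$. Both stop with positive probability in each step: the first because of discounting, the second because $L^\top\mathbf 1=A^\top x>0$.

Fix $Z\subseteq S$. Let $G$ be the inverse of the principal submatrix of $L$ on $S\setminus Z$, padded with zeros, and let $J=BG$. Before $Z$ is hit, the forward chain from $s$ visits $t$ an expected $G_{st}y_t$ times, and the backward chain from $t$ visits $s$ an expected $G_{st}y_s$ times. Let $h(t,s)$ be the probability that the backward chain from $t$ visits $s$ no later than its first visit to $Z$. We claim that
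$$\sum_{a\in\mathrm{Act}(s)}|J_{at}|\le2h(t,s).\tag{1}$$

For $t\in Z$ the left side is zero. For $t\notin Z$ and $s\in Z$ it equals $\sum_{s'}K_{ss'}G_{s't}=h(t,s)$.

Now let $s,t\notin Z$. The backward chain gives $G_{st}=h(t,s)G_{ss}$. The forward chain from $s'$ hits $s$ before $Z$ with probability $G_{s's}/G_{ss}\le1$. Counting only its visits to $t$ from that moment on gives $G_{s't}\ge h(t,s)G_{s's}$. Hence, for $a\in\mathrm{Act}(s)$,
$$J_{at}=x_a\Big(G_{st}-\sum_{s'}p_a(s')G_{s't}\Big)\le h(t,s)J_{as},\qquad J_{as}\ge0 .$$
Moreover, $\sum_{a\in\mathrm{Act}(s)}J_{at}=(LG)_{st}$ is $1$ for $t=s$ and $0$ otherwise. So the positive terms $J_{at}$ sum to at most $h(t,s)$, and the negative terms have no greater total absolute value. This proves (1). Taking $Z=\emptyset$ shows that the entries of $\Gamma$ are bounded by $2$.

Given weights $w$, let $\gamma_s$ be the largest weight of a row in $\mathrm{Act}(s)$. Put each state $s$ into $Z$ independently with probability $\gamma_s$, and let $\Gamma'=JN$. Only the rows in $Z$ of $I-LG$ can be nonzero. Thus $\Gamma-\Gamma'=BL^{-1}(I-LG)N$ has rank at most $|Z|$, and $\mathbb E|Z|\le\|w\|_1$.

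By (1), we have $\sum_aw_aJ_{at}^2\le4\sum_s\gamma_sh(t,s)$. Fix a backward trajectory from $t$, and let $s_1,s_2,\dots$ be its distinct states in order of first visit. Averaged over $Z$, its contribution to $\sum_s\gamma_sh(t,s)$ is
$$\sum_i\gamma_{s_i}\prod_{j<i}(1-\gamma_{s_j})\le1 .$$
Summing over the weighted columns gives $\mathbb E\sum_{i,j}w_iw_j(\Gamma'_{ij})^2\le4\|w\|_1$. Some choice of $Z$ therefore satisfies Definition 6 with $C=5$. ∎

The following theorem is proved in Section 4.

**Theorem 8.** Fix a constant $C$.[^1] Let $M$ be $C$-compressible, with $d$ rows and columns in total. Suppose that some $u^*$ satisfies $Mu^*\ge b$ and $\|u^*\|_1+\|Mu^*-b\|_1\le Cd$. Then with high probability one can compute $u$ with $Mu\ge b-\frac1{20}$ and $\|u\|\le d^{O(1)}$, using $\tilde O(\sqrt d)$ products with $M$ and $M^\top$ and $\tilde O(d^{3/2})$ further operations. It suffices to compute the products to accuracy $2^{-\operatorname{polylog}d}$.

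[^1]: Constants hidden in Section 4 and in the appendix may depend on $C$.

### 3.2 Solving discounted MDPs

Call $(x,v)$ *$\mu$-centred* if $x$ is a flow, $x_az_a\ge\mu$ for all $a$, and $x^\top z\le4\mu n$. One application of Theorem 8 changes $\mu$ by a constant factor.

**Lemma 9.** Let $(x,v)$ be $\mu$-centred for rewards $r\in\mathbb R^n$, and let $\mu'\in\{0.7\mu,\,1.1\mu\}$. One application of Theorem 8, with $d=5n+1$ and an absolute constant $C$, yields $x^+>0$ and $v^+$ with
$$A^\top x^+=A^\top x,\qquad x^+_az^+_a\ge1.01\mu',\qquad (x^+)^\top z^+\le3.9\mu'n .$$

*Proof.* Let $\kappa=1$ if $\mu'=0.7\mu$, and $\kappa=2$ otherwise. Put $\pi_a=x_az_a/\mu\ge1$. The unknown is $u=(u',u'')\in\mathbb R^{2n}$, and we set
$$\xi=(I-\Gamma^\top)u',\qquad\zeta=\Gamma u''.$$
Then $B^\top\xi=0$ and $\zeta$ lies in the range of $B$, so $\xi^\top\zeta=0$. Consider the inequalities
$$1+\xi_a\ge0,\qquad \pi_a+\zeta_a\ge0,\qquad(1+\xi_a)+(\pi_a+\zeta_a)\ge2\kappa\qquad\text{for all }a,$$
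$$\frac1n\sum_a(\pi_a+\pi_a\xi_a+\zeta_a)\le\kappa^2 .$$
Their matrix is $O(1)$-compressible by Lemma 7. The last row has bounded entries because $\sum_a\pi_a\le4n$.

To exhibit a solution, take $(x^*,v^*)$ from Fact 4 with parameter $\kappa^2\mu$. Put $u'_a=x^*_a/x_a-1$ and $u''=B(v^*-v)/\mu$. Then $\xi=u'$, $\zeta=u''$, and
$$(1+\xi_a)(\pi_a+\zeta_a)=\kappa^2$$
with both factors positive. This gives the first three families of inequalities. Summing over $a$ gives the last inequality with equality. It follows that
$$\sum_a\big(\pi_a(1+\xi_a)+(\pi_a+\zeta_a)\big)=\sum_a\pi_a+\kappa^2n\le8n,$$
so the solution and its slacks have $\ell_1$-norm $O(n)$.

Now let $u$ be the output of Theorem 8, and put
$$x_a^+=x_a(1+\xi_a/2),\qquad v^+=v+\tfrac\mu2L^{-1}Nu''.$$
Then $A^\top x^+=A^\top x$ and $x_a^+z_a^+=\frac\mu4(2+\xi_a)(2\pi_a+\zeta_a)$. Both factors are at least $\frac{19}{20}$, and their sum is at least $2+2\kappa-\frac1{20}$. Together with the last inequality and $\xi^\top\zeta=0$, this gives
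$$x_a^+z_a^+\ge\tfrac{19}{80}(1+2\kappa)\mu,\qquad (x^+)^\top z^+\le\tfrac12\big(4+\kappa^2+\tfrac1{20}\big)\mu n .$$
For $\kappa=1$ these bounds are $0.7125\mu$ and $2.525\mu n$. For $\kappa=2$ they are $1.1875\mu$ and $4.025\mu n$. In both cases the claim holds with room to spare. ∎

**Theorem 10.** For a $\delta$-discounted MDP of size $m$ with $n$ actions, an $\varepsilon$-certificate can be computed in expected time $m\sqrt n\cdot\operatorname{polylog}(m/(\delta\varepsilon))$.

*Proof.* Add to each state an action with reward $0$ that stops immediately. This preserves the values and at most doubles $n$, which from now on counts all actions. Start with $x_a=n$ on the new actions and $x_a=1$ on the others, so that $1\le A^\top x\le2n$. For the artificial rewards $-1/x_a$, the pair $(x,0)$ is $1$-centred.

We apply Lemma 9 repeatedly and call each application a *phase*. Allowing for numerical errors, we maintain $\frac12\le A^\top x\le3n$. This implies $\|x\|_1\le\mathbf 1^\top A^\top x/\delta\le3n^2/\delta$.

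First increase $\mu$ until $\mu\ge600n^2/\delta$, and then switch to the true rewards. The products $x_az_a$ change by at most $2\|x\|_1\le\mu/100$ in total, so the pair remains $\mu$-centred.

Next decrease $\mu$ until $8\mu n\le\varepsilon\delta$. Every state has $\sum_{a\in\mathrm{Act}(s)}x_a\ge\frac12$, and hence an action of slack at most $\varepsilon\delta$. If this is the new action, whose slack is $v_s$, then any original action does at least as well, because $v\ge0$ and $r\ge0$. We thus obtain a certificate for the original MDP after $O(\log(n/(\delta\varepsilon)))$ phases.

Each phase needs $\tilde O(\sqrt n)$ products with $A$, $L^{-1}$ and their transposes. The row and column sums of $L$ are positive, so one additional row and column turn it into an Eulerian Laplacian. Moreover, $(L+L^\top)/2\succeq I/4$ by diagonal dominance, and $\|L\|$ is polynomial in $n/\delta$. By Fact 3, each product takes time $\tilde O(m)$.

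An entry of $x$ shrinks by a factor of at most $3$ per phase, so $1/x_a$ and $\mu^{\pm1}$ stay polynomial in $n/(\delta\varepsilon)$. Computing $x^+$ and $v^+$ with inverse-polynomial error therefore preserves the inequalities of Lemma 9 and our bounds on $A^\top x$. The small drift of $A^\top x$ is harmless, since each phase applies Fact 4 to the current flow. All these conditions can be checked in time $O(m)$, and a phase that fails or exceeds its time bound is repeated. ∎

### 3.3 Model checking using generalized Rabin pairs

Given an MDP with $k$ generalized Rabin pairs, we proceed as follows.

1. For each $i$, compute the MECs among the end components that avoid $F_i$, and keep those that meet every $I_i^j$. Let $W$ be the union of the retained MECs. The maximal probability of the GRP condition equals that of reaching $W$ [CGK13].
2. Merge $W$ into an absorbing state *win*. Contract every other MEC, keeping only the actions that can leave it, and make it absorbing if none remain. This preserves the values, and every strategy is now absorbed almost surely [dA97, HM18]. The *horizon* $H$ is the maximal expected time to absorption, or $1$ if that is larger.
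3. For $\delta=\frac12,\frac14,\dots$, restrict each $p_a$ to the non-absorbing states and multiply it by $1-\delta$. Compute an $\varepsilon/3$-certificate $(v^-,\sigma)$ for the rewards $(1-\delta)p_a(\mathit{win})$, and one with vector $v^+$ for these rewards increased by $\delta$. Stop when all intervals $[v^-_s-\varepsilon/3,\,v_s^+]$ have length at most $\varepsilon$.

**Theorem 11.** Given an MDP of size $m$ with $k$ generalized Rabin pairs, one can compute an $\varepsilon$-optimal strategy and, for every state, an interval of length at most $\varepsilon$ that contains the maximal satisfaction probability. The expected time is
$$\tilde O(km)+O\Big(|S|\sum_{i=1}^k\ell_i\Big)+m^{3/2}\operatorname{polylog}(mH/\varepsilon).$$
The output is always correct, and $H$ need not be known.

*Proof.* A MEC decomposition takes expected time $\tilde O(m)$ [CDHS19], which accounts for steps 1 and 2.

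In step 3, think of the run as being killed with probability $\delta$ before each move. The first objective is the probability of reaching *win* alive. The second also counts killed runs as successful. Under every strategy, the true probability lies between the two, and they differ by at most $\delta H$. Hence the intervals are correct, $\sigma$ achieves at least their lower ends, and the loop stops once $\delta\le\varepsilon/(3H)$. Theorem 10 gives the time bound.

The strategy lifts to the original MDP in the usual way. It navigates inside a contracted MEC to the chosen exit, and it randomizes inside an accepting MEC once $W$ is reached. ∎

*Remark 12.* A product with $L^{-1}$ evaluates, for some reward vector, the strategy that plays actions in proportion to $x$. A product with $L^{-\top}$ computes expected numbers of visits under that strategy. So $\tilde O(\sqrt n)$ such evaluations, of only logarithmically many Markov chains, suffice to solve an MDP.

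The last term of Theorem 11 is $m^{3/2+o(1)}$ whenever $H/\varepsilon\le2^{m^{o(1)}}$. For exponentially large horizons we claim no improvement. On dense models, the bound of [BLL+21] can be better than ours.

## 4 Compressible Systems of Inequalities

In this section, we prove Theorem 8. The notation is independent of Section 3. We pad $M$ with zero columns so that $d$ is a sufficiently large power of two. After replacing $b$ by $40b-1$ and $u^*$ by $40u^*$, we may assume that
$$z^*:=Mu^*-b\ge1,\qquad\|u^*\|_1+\|z^*\|_1=O(d),$$
and it suffices to find $u$ with $Mu-b\ge-1$.

Let $\theta=\sqrt d\ln d$ and $T=\theta\ln^2d$. Let $\eta$ be the largest power of two that is at most $(\ln d)^{-3}$.

### 4.1 Configurations

We average the solutions of a sequence of weighted least-squares problems. Every row and column keeps a counter, and its weight doubles when the counter overflows. A row whose weight reaches $1$ is protected from then on by a logarithmic barrier on its accumulated slack.

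**Definition 13 (Configuration).** An *index* is a row or a column. A *configuration* gives every index $\ell$ a weight $w_\ell>0$ and one of two types.

- An *ordinary* index has a counter $g_\ell\in\mathbb R$. All columns are ordinary. An ordinary row has target $t_i=|g_i|$.
- A *guarded* row has a reserve $q_i>0$ and a checkpoint $\bar q_i>0$. With $\varphi_i=\ln(\bar q_i/q_i)$, its weight is $w_i=16d/q_i^2$ and its target is $t_i=q_i(1+\varphi_i)/16$.

The *trial point* $u$ minimizes
$$\sum_{\text{columns }j}\frac{(u_j-w_jg_j)^2}{w_j}+\sum_{\text{rows }i}w_i(z_i-t_i)^2,\qquad\text{where }z=Mu-b.\tag{2}$$
The *velocity* is $e_j=u_j/w_j-g_j$ for a column, $e_i=z_i-\max(g_i,0)$ for an ordinary row, and $e_i=z_i$ for a guarded row. The *energy* is $\mathcal E=\sum_\ell w_\ell e_\ell^2$.

Let $W_r$ and $W_c$ be the diagonal matrices of row and column weights, and put
$$P=W_c^{-1}+M^\top W_rM,\qquad Q=W_r^{-1}+MW_cM^\top .$$
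Computing the trial point amounts to solving a linear system in $P$. The *resistance* of a row $M_i$ is $\rho_i=M_iP^{-1}M_i^\top$, and that of a column $M^j$ is $\rho_j=(M^j)^\top Q^{-1}M^j$. Note that $\rho_\ell\le1/w_\ell$.

### 4.2 An iterative algorithm

We use two procedures.

- **Promote**$(\ell)$ sets $g_\ell=0$ and raises $w_\ell$ to $\eta$. For a column, it does so by successive doublings and calls Flatten after each of them.
- **Flatten** computes estimates $\rho_i\le\tilde\rho_i\le2\rho_i$ for the ordinary rows. If some $\tilde\rho_i$ exceeds $4/\eta$, it promotes that row and repeats.

Initially all indices are ordinary, with weight $1/d$ and counter $0$. We repeat the following until the step sizes $h$ sum to at least $T$.

1. Compute the trial point, the velocities and the energy.
2. Call an ordinary index *wide* if $\eta e_\ell^2>64(\mathcal E+\theta^2)$. If there is a wide index, promote it and return to 1.
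3. *(Step.)* Put $h=\eta d/(\mathcal E+\theta^2)$. Add $he_\ell$ to every counter and every reserve.
4. *(Overflow.)* For every ordinary index with $|g_\ell|\ge\theta$, set $g_\ell=0$ and double $w_\ell$. A row that reaches weight $1$ becomes guarded, with $q_i=\bar q_i=4\sqrt d$.
5. *(Renewal.)* For every guarded row with $|\varphi_i|\ge\frac12$, set $\bar q_i=q_i$. Then call Flatten.

The output is the average of the trial points used in steps, weighted by $h$.

The following invariants are immediate.

- A promoted index has weight below $\eta/2$. For a wide index this follows from $w_\ell e_\ell^2\le\mathcal E$, and in Flatten it follows from $\rho_i\le1/w_i$.
- Before a step, $|g_\ell|<\theta$ and $|\varphi_i|<\frac12$.
- In a step, $h\le1$ and $h\mathcal E\le d/4$. Thus $|he_i|\le q_i/8$ for guarded rows. Since no index is wide, $|he_\ell|\le\theta$ for ordinary indices.
- Consequently, $|g_\ell|\le2\theta$ and $|\varphi_i|\le1$ at all times.

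**Theorem 14.** The output $u$ satisfies $Mu-b\ge-1$. The algorithm performs $\tilde O(\sqrt d)$ steps, promotions and renewals. Throughout, all weights, their reciprocals and all trial points are bounded by $d^{O(1)}$, and $\sum_\ell\min(w_\ell,1)=\tilde O(\sqrt d)$.

The proof is in Appendix A.

### 4.3 Solving the linear systems

It remains to solve each system in $P$ with $\tilde O(1)$ products and $\tilde O(d)$ further operations, amortized. We reduce it to a system of dimension $\tilde O(\sqrt d)$, for which a dense preconditioner is affordable.

For positive definite matrices, let $\operatorname{dist}(G,G')=\sum_i|\ln\lambda_i(G^{-1}G')|$, where the $\lambda_i$ are the eigenvalues. This is a metric [Bha03].

**Lemma 15.** Let $G_0=I,G_1,\dots,G_R$ be positive definite $p\times p$ matrices with eigenvalues in $[1,d^{O(1)}]$, where $p,R\le d^{O(1)}$. Suppose that they are presented one at a time through matrix–vector products, and let $V=\sum_t\operatorname{dist}(G_{t-1},G_t)$. With high probability, one can maintain a matrix $F$ with $\frac14I\preceq F^\top G_tF\preceq4I$, using $\tilde O(R+V)$ products and $\tilde O((R+V)p^2)$ further operations.

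*Proof.* Start with $F=I$. Let $D=F^\top G_tF$ and $\Psi=\sum_i|\ln\lambda_i(D)|$. Changes of $G_t$ increase $\Psi$ by at most $V$ in total.

Take a random unit vector $y$ and a sufficiently large $\nu=O(\log d)$. If $\|D^\nu y\|<3^\nu$, then $D\preceq4I$ with high probability. Otherwise, the unit vector $y'=D^\nu y/\|D^\nu y\|$ is within distance $(2/3)^\nu$ of the span of the eigenvectors with eigenvalue at least $2$. In that case, replace $F$ by $F\big(I-(1-2^{-1/2})y'y'^\top\big)$.

If $y'$ lay exactly in that span, the eigenvalues there would stay at least $1$ and their product would halve, while the others would not change. So $\Psi$ would drop by $\ln2$. The small deviation of $y'$ alters this by $o(1)$.

Once $D\preceq4I$, apply the same test to $4I-D$ with threshold $3.6^\nu$. It either confirms $D\succeq\frac14I$, or finds a vector negligibly far from the eigenspaces with eigenvalue at most $\frac12$. Stretching that direction by $\sqrt2$ lowers $\Psi$ by $\ln2-o(1)$. We repeat until both tests pass. Since $\Psi\ge0$, there are $O(V)$ updates in total. ∎

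*Proof of Theorem 8.* The resistance $\rho_i$ is the squared norm of the vector $\big(W_c^{-1/2}P^{-1}M_i^\top,\;W_r^{1/2}MP^{-1}M_i^\top\big)$. As in [SS11], a fresh Johnson–Lindenstrauss projection estimates all these norms from $O(\log d)$ systems in $P$. By Theorem 14, we therefore need to solve $\tilde O(\sqrt d)$ systems in total.

Every ordinary row always has $\rho_i\le8/\eta$. Indeed, initially $\rho_i\le C^2$, and after Flatten $\rho_i\le4/\eta$. Until the next call of Flatten is complete, $P$ decreases by a factor of at most $2$.

*Sampling rows.* Let $\bar w_i=16d/\bar q_i^2$ for guarded rows, and $\bar w_\ell=w_\ell$ otherwise. These weights agree with $w$ up to a constant factor. Put $\alpha=\eta/\ln^2d$, and draw independent uniform numbers $U_i\in[0,1]$ once. Define new row weights by
$$\tilde w_i=\begin{cases}\bar w_i&\text{if $i$ is guarded,}\\ \max(w_i,\alpha)&\text{if $i$ is ordinary and }U_i\le w_i/\alpha,\\0&\text{otherwise.}\end{cases}$$
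Let $\tilde P$ be $P$ with these row weights.

Assume for the moment that all systems are solved exactly, so that the run is independent of the $U_i$. Since $\alpha\rho_i\le8/\ln^2d$, Fact 5 shows that with high probability $\tilde P$ and $P$ agree up to a constant factor throughout. By Theorem 14 and the scalar Chernoff bound, at most $p=\tilde O(\sqrt d)$ rows ever have $\tilde w_i>0$. Each of them changes its weight $O(\log d)$ times, apart from renewals.

*Reducing the dimension.* Let $Y$ have $p$ rows. Each sampled row $i$ occupies one of them, with the single nonzero entry $\sqrt{\tilde w_i}$ in position $i$. Unused rows of $Y$ are zero. By the Woodbury identity,
$$\tilde P^{-1}=W_c-W_cM^\top Y^\top G^{-1}YMW_c,\qquad G=I+YMW_cM^\top Y^\top .$$
The eigenvalues of $G$ lie in $[1,d^{O(1)}]$. Changing one row of $Y$ changes $G$ by a matrix of rank at most two, and so moves it by distance $O(\log d)$. An increase of $W_c$ moves $G$ by exactly the increase of $\ln\det G$. These increases sum to at most $O(p\log d)$ plus the distance travelled through changes of $Y$. Hence $V=\tilde O(\sqrt d)$.

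Lemma 15 now maintains a preconditioner $FF^\top$ for $G$ within the claimed bounds, because $p^2=\tilde O(d)$. Preconditioned Richardson iteration solves systems in $G$, hence in $\tilde P$, and a second such iteration solves systems in $P$. Each solution costs $\tilde O(1)$ products and $\tilde O(d)$ further operations.

*Numerical errors.* Each of these routines multiplies polylogarithmically many matrices of polynomial norm. Products of accuracy $2^{-\operatorname{polylog}d}$ therefore give results with error below any prescribed inverse polynomial.

To justify independence from the $U_i$, we follow [LS15]. We add independent uniform noise from $[-d^{-c},d^{-c}]$ to the computed entries of $u$, $z$ and $\tilde\rho$, having computed them with much smaller error. The run is then within inverse-polynomial total variation distance of a run in which the noise is added to the exact values. That run is independent of the $U_i$. For a large constant $c$, the noise perturbs the identities in Appendix A by $d^{-c+O(1)}$, which the estimates there absorb. ∎

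## 5 Conclusions

We have shown that the numerical step of probabilistic model checking can be performed in time $\tilde O(m^{3/2})$, with certified error and polylogarithmic dependence on the horizon. Together with generalized Rabin pairs and near-linear MEC decomposition, this makes the entire analysis of the product subquadratic for a fixed specification and a polynomial horizon. The algorithm has not been implemented, and we have not optimized its logarithmic factors. Two directions remain open: (1) to remove the dependence on the horizon altogether; and (2) to reach near-linear time, as is possible for Markov chains.

## A Proof of Theorem 14 (correctness of the iteration)

### A.1 Soundness

Define the potential $\Phi=\sum_\ell\Phi_\ell$ by
$$\Phi_\ell=\begin{cases}\frac12w_\ell g_\ell^2-g_\ell u^*_\ell&\text{for a column,}\\[2pt] \frac12w_\ell g_\ell^2-w_\ell g_\ell z^*_\ell&\text{for an ordinary row,}\\[2pt] \frac d2\varphi_\ell^2-d\ln\frac{q_\ell}{4\sqrt d}+\frac{16dz^*_\ell}{q_\ell}&\text{for a guarded row.}\end{cases}$$
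Initially $\Phi=0$.

**Lemma 16.** A step decreases $\Phi$ by at least $h\mathcal E/2$.

*Proof.* Put $f_j=e_j$ for columns and $f_i=w_i(z_i-t_i)$ for rows. Optimality in (2) says that $f_c+M^\top f_r=0$, where $f_c$ and $f_r$ are the column and row parts of $f$. Hence
$$\sum_jf_j(u_j-u_j^*)+\sum_if_i(z_i-z_i^*)=0.\tag{3}$$
It suffices to show that the change of each $\Phi_\ell$ is at most $h$ times its term in (3), minus $hw_\ell e_\ell^2/2$. We omit subscripts.

For a column, the change is $he(wg-u^*)+h^2we^2/2$, while the term in (3) is $e(wg-u^*)+we^2$. The bound follows from $h\le1$.

For an ordinary row, the change is $hwe(g-z^*)+h^2we^2/2$. With $g^\pm=\max(\pm g,0)$, the term in (3) is
$$w(e-g^-)(e+g^+-z^*)=we(g-z^*)+we^2+wg^-z^*.$$
The last summand is nonnegative, so the bound follows again.

For a guarded row, let $\tau=hz/q$. Then $|\tau|\le\frac18$ and $16d\tau^2=h^2wz^2$. We have
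$$\ln(1+\tau)\ge\tau-\tau^2,\qquad\ln^2(1+\tau)\le2\tau^2,\qquad(1+\tau)^{-1}\le1-\tau+2\tau^2.$$
So the change is at most
$$-d(1+\varphi)\tau+\tfrac3{16}h^2wz^2-hwzz^*+2h^2wz^2z^*/q .$$
On the other hand,
$$hf(z-z^*)=hwz^2-hwzz^*-d(1+\varphi)\tau+hd(1+\varphi)z^*/q .$$
The first expression exceeds the second by at most
$$-\tfrac{13}{16}hwz^2+\frac{hz^*}q\Big(2hwz^2-\frac d2\Big).$$
The bracket is nonpositive because $h\mathcal E\le d/4$. ∎

For a finite prefix of the run, let $\Omega$ be the sum, over all overflows, of the weight before doubling. Let $R$ be the number of renewals.

**Lemma 17.** At all times, the weights are at most $d^3$. The trial points, reserves and energies are at most $d^{O(1)}$. Moreover,
$$\frac12\sum_{\text{steps}}h\mathcal E+\frac{\theta^2}4\Omega+\frac d8R+\sum_{i\text{ guarded}}\frac{16d}{q_i}=O(\theta d\log d).\tag{4}$$

*Proof.* We argue by induction along the run. One operation at most doubles a weight or raises it to $\eta$, so we may assume that all weights so far are at most $2d^3$.

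We have $\|b\|\le d^{O(1)}$, and guarded rows have $w_it_i^2\le d$. Comparing the minimum of (2) with its value at $u=0$ therefore bounds $u$, $z$ and $\mathcal E$ by $d^{O(1)}$. The step sizes sum to at most $T+1$, so the reserves are also at most $d^{O(1)}$.

Each reset of a counter at least doubles its weight, so each counter is reset $O(\log d)$ times. A reset removes both terms of $\Phi_\ell$. Removing the linear term raises $\Phi$ by at most $2\theta|u^*_j|$ or $2\theta z^*_i$, which totals $O(\theta d\log d)$. Removing the quadratic term never raises $\Phi$, and at an overflow it lowers $\Phi$ by at least $w_\ell\theta^2/2$. Guarding row $i$ adds $4\sqrt d\,z_i^*$, and a renewal subtracts at least $d/8$. With Lemma 16, we get
$$\Phi\le O(\theta d\log d)-\frac12\sum h\mathcal E-\frac{\theta^2}2\Omega-\frac d8R .$$

Every guarded row once overflowed at weight $\frac12$, so there are at most $2\Omega$ of them. Since $z^*\ge1$,
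$$\Phi\ge-O(\theta d)-O(d\log d)\,\Omega+\sum_{i\text{ guarded}}\frac{16d}{q_i}.$$
For large $d$, the factor $O(d\log d)$ is less than $\theta^2/4$, and (4) follows.

By (4), ordinary weights are $O(\sqrt d)$ and guarded weights are $O(d^2\log^4d)$. Both are below $d^3$, which closes the induction. ∎

**Lemma 18.** The output satisfies $Mu-b\ge-1$.

*Proof.* Fix a row $i$. While it is ordinary, $z_i\ge e_i$. Between two resets, the terms $he_i$ sum to the value of the counter, which is at least $-2\theta$. While the row is guarded, the terms $hz_i$ sum to $q_i-4\sqrt d$. Hence $\sum hz_i\ge-O(\theta\log d)$. Dividing by $\sum h\ge\theta\ln^2d$ proves the claim. ∎

### A.2 Termination

Every step has $h(\mathcal E+\theta^2)=\eta d$. By (4) and $\sum h\le T+1$, there are $\tilde O(\sqrt d)$ steps. Also by (4), $\Omega$ and $R$ are $\tilde O(\sqrt d)$. It remains to count promotions, and this is where compressibility is used. Put
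$$\Delta(w)=\det(I+W_cM^\top W_rM)=\det W_c\det P=\det W_r\det Q .$$
By the matrix determinant lemma, adding $\lambda$ to $w_\ell$ multiplies $\Delta$ by $1+\lambda\rho_\ell$.

**Lemma 19.** If all weights are at most $d^{O(1)}$, then
$$0\le\ln\Delta(w)\le O(\log d)\Big(1+\sum_\ell\min(w_\ell,1)\Big).$$

*Proof.* Let $\Lambda=1+\sum_\ell\min(w_\ell,1)$. Apply Definition 6 to the weights $\min(w_\ell,1)$. In the resulting $M'$, set the rows and columns of weight above $1$ to zero. There are at most $\Lambda$ of these. Thus $W_r^{1/2}MW_c^{1/2}$ is the sum of a matrix of rank $O(\Lambda)$ and a matrix of squared Frobenius norm $O(\Lambda)$.

In terms of its singular values, $\ln\Delta=\sum_i\ln(1+\sigma_i^2)$. The largest $O(\Lambda)$ of them contribute $O(\log d)$ each. By the Eckart–Young theorem, the squares of the others sum to $O(\Lambda)$. ∎

**Lemma 20.** Suppose that a wide index $\ell$ with $\eta\rho_\ell\le1$ is promoted, and that no other index is promoted meanwhile. Then the new energy is at least $9(\mathcal E+\theta^2)$.

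*Proof.* We omit the subscript $\ell$ and use primes for the new values. For a row, subtracting the old normal equations of (2) from the new ones gives $z'-z=-\rho\big((\eta-w)z'+w|g|\big)$. Hence
$$e'=z'=\frac{z-\rho w|g|}{1+(\eta-w)\rho}.$$
For a column, write the normal equations as $Qf_r=MW_cg_c-b-t$ and $f_c=-M^\top f_r$, where $g_c$ is the vector of column counters. The same subtraction gives
$$e'=\frac{e+\rho wg}{1+(\eta-w)\rho}.$$
In both cases $|e'|\ge(|e|-2\theta)/2$. A wide index has $|e|\ge8\theta$, so $|e'|\ge\frac38|e|$. The new energy is therefore at least $\eta e'^2\ge9(\mathcal E+\theta^2)$. ∎

**Lemma 21.** There are $\tilde O(\sqrt d)$ promotions, and $\sum_\ell\min(w_\ell,1)=\tilde O(\sqrt d)$ throughout.

*Proof.* Call a promotion *productive* if $\eta\rho_\ell>1$ and no other promotion occurs during it. All promotions made by Flatten are productive. Let $X$ be the number of productive promotions in a finite prefix of the run.

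The energy is at most $d^{O(1)}$. By Lemma 20, only $O(\log d)$ promotions can therefore occur in succession without a step or a productive promotion. So the total number of promotions is $\tilde O(\sqrt d)+O(X\log d)$. Each adds weight at most $\eta$, and overflows add $\Omega$ in total. Hence
$$\sum_\ell\min(w_\ell,1)\le\tilde O(\sqrt d)+O(\eta X\log d).\tag{5}$$

Consider $\ln\Delta(\bar w)$, with $\bar w$ as in Section 4.3. The weights $\bar w$ and $w$ agree up to a constant factor, and hence so do the corresponding resistances. A productive promotion adds weight at least $\eta/2$, so it raises $\ln\Delta(\bar w)$ by at least a positive constant. A renewal changes one weight by a constant factor, so it changes $\ln\Delta(\bar w)$ by $O(1)$. No other operation decreases it. Lemma 19 and (5) give
$$X\le\tilde O(\sqrt d)+O(\eta\log^2d)\,X .$$
Since $\eta\le(\ln d)^{-3}$, we obtain $X=\tilde O(\sqrt d)$, and both claims follow. ∎

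These bounds hold for every finite prefix, so the algorithm terminates. Together with Lemmas 17 and 18, they prove Theorem 14. ∎
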